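\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\QC}{\mathsf{QC}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\af}{\mathrm{aff}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
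\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\setcounter{tocdepth}{1}

\title[Peterson's isomorphisms for affine flag manifolds]{Peterson's isomorphisms for affine flag manifolds and the periodic Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14N35; Secondary 14M15, 17B67, 37J35}

\begin{abstract}
Let $X_J$ be a partial flag manifold of an affine Kac-Moody group of any type. Stable maps to $X_J$ define an equivariant quantum cohomology ring once the null root $\delta$ is inverted. We prove that the spectra of these rings, for all $J$, are the strata of one smooth finite dimensional variety $Y$, the Peterson variety in the flag manifold of the Langlands dual loop group. Schubert classes on the open stratum restrict to Schubert classes on the other strata. We also prove a loop group form of the ``quantum equals affine'' theorem. The sections of line bundles on $Y$ have a Schubert basis indexed by the Tits cone. Its structure constants are the Gromov-Witten invariants, and it is given by explicit triangular series in a completed group algebra. At $\delta=0$ we obtain finite dimensional quantum rings for all parahoric subgroups, with presentations by integrals of motion. For the Iwahori subgroup this is the ring of Mare and Mihalcea. The equivariant spectra of these rings glue to the family of abelian varieties of the periodic Toda lattice.
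\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a complex simple Lie group. Peterson \cite{Pe} organized the quantum cohomology rings of all flag manifolds $G/P$ around a single subvariety of the Langlands dual flag manifold, and he announced two isomorphisms. The first identifies $\QH^*(G/P)$ with the coordinate ring of a stratum of this variety. For the open stratum this is Kostant's form \cite{Ko2} of the theorem of Givental and Kim \cite{GK,Kim} on the Toda lattice. The second isomorphism, known as ``quantum equals affine'', identifies localizations of $\QH^*(G/B)$ and of the homology of the affine Grassmannian, and it matches the Schubert bases. Lam and Shimozono \cite{LS} proved the second statement. The first was proved by Rietsch \cite{Ri} in type $A$ and by Chow \cite{Ch} in general. Li, Rietsch and Yang \cite{LRY} recently proposed an extension to Schubert varieties.

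Much less is known for flag manifolds of loop groups. Guest and Otofuji \cite{GO} and Mare \cite{Ma} showed that a quantum product with the expected properties would be governed by the periodic Toda lattice. Mare and Mihalcea \cite{MM} defined quantum Chevalley operators on the full affine flag manifold using curve neighborhoods. These operators commute only modulo the monomial $q^c$ of the null coroot, but their level zero combinations commute. This gives a ring $\QH^*_\af(G/B)$, whose relations are the periodic Toda integrals. Braverman \cite{Br1} computed a $J$-function for the full affine flag manifold, and in \cite[\S 6]{Br2} he pointed to the problem of defining and computing the quantum cohomology of all partial affine flag manifolds.

The purpose of this paper is to prove analogues of both of Peterson's isomorphisms for all affine flag manifolds, twisted or untwisted. Although these manifolds are infinite dimensional, their Peterson variety turns out to be smooth and of finite dimension. It is obtained from the phase space of the Toda equations by adding the points at which solutions have poles. The added strata carry the quantum cohomology of the partial flag manifolds.

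\subsection{Statement of results}
Let $\g$ be an affine Kac-Moody algebra with Cartan subalgebra $\h$, simple roots $\alpha_i$ indexed by $I=\{0,\dots,n\}$, null root $\delta$, null coroot $c$ and Weyl group $W$. For $J\subsetneq I$ let $X_J$ be Kashiwara's thick partial flag manifold, and let $X=X_\emptyset$. The equivariant Schubert classes $\sigma^w$ of $X_J$ are indexed by the set $W^J$ of minimal coset representatives. Put
\[ R=\C[\alpha_0,\dots,\alpha_n,\delta^{-1}],\qquad \QH_T^*(X_J)=\bigoplus_{w\in W^J}R[q_j: j\notin J]\,\sigma^w. \]
In \S\S\ref{s:gw}--\ref{s:psi} we show that the three-point invariants of stable maps to $X_J$ make this module a commutative associative ring. The inversion of $\delta$ cannot be avoided; see Example \ref{ex:sl2}.

Let $e_i,f_i$ be the Chevalley generators of the Langlands dual algebra $\check\g$. Its thick flag manifold $\check X$ has a base point $o$, fixed by the negative Borel subalgebra $\fb_-$. It is the union of the orbits $N\dot wo$ of the positive pro-unipotent group $N$. Put $f=\sum\epsilon_if_i$, where $\epsilon_i=(\alpha_i^\vee|\alpha_i^\vee)/2$. The invariant form turns a point $a\in\Spec R$ into an element $a^\flat$ of the dual Cartan subalgebra, modulo the center. The \emph{affine Peterson variety} is the closed subscheme
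\[ Y=\Bigl\{(a,go)\in\Spec R\times\check X:\ \Ad(g^{-1})(f+a^\flat)\in\fb_-\oplus\bigoplus_{i\in I}\C e_i\Bigr\}. \]
Let $w_J$ be the longest element of $W_J$, and let $Y_J$ be the scheme-theoretic intersection of $Y$ with $\Spec R\times N\dot w_Jo$. Our first main result is proved in \S\ref{s:poles}.

\begin{thm}\label{T:A}
\begin{itemize}
\item[(a)] The scheme $Y$ is irreducible, and smooth over $\Spec R$ of relative dimension $2n+1$. It is the disjoint union of the strata $Y_J$ for $J\subsetneq I$, and $Y_J$ has codimension $|J|$.
\item[(b)] For each $J$ there is an isomorphism of $R$-algebras $\QH_T^*(X_J)\simeq\cO(Y_J)$. Up to a nonzero constant, it sends $q_j$ to the coefficient of $e_j$ in $\Ad(g^{-1})(f+a^\flat)$, where $g\in N\dot w_J$.
\item[(c)] For $w\in W^J$, the function $\sigma^w$ on $Y_\emptyset$ extends regularly across $Y_J$. Its restriction to $Y_J$ is the Schubert class $\sigma^w$ of $X_J$.
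\end{itemize}
\end{thm}

To state the second result, let $P^\vee=\{\nu\in\h:\la\alpha_i,\nu\ra\in\Z\text{ for all }i\}$, and adjoin monomials $q^\nu$, $\nu\in P^\vee$, to $\QH_T^*(X)$. Each $\mu\in P^\vee$ in the Tits cone is uniquely $w\mu^+$, with $\mu^+$ dominant and $w$ of minimal length. Define
\[ \xi_\mu=q^{-\mu^+}\sigma^w,\qquad \mathbf P=\bigoplus_\mu R\,\xi_\mu. \]
For $\nu=v\nu^+$, write $\nu\preceq\mu$ if $\nu^+<\mu^+$ in dominance order, or if $\nu^+=\mu^+$ and $v\ge w$. Let $F$ be the field of rational functions on $\h$. Let $F(\!(P^\vee)\!)$ be the ring of series $\sum m_\nu t^\nu$ over $F$ which are supported in a finite union of sets $\{\nu\le\kappa\}$. Finally, for dominant $\kappa\in P^\vee$ let $\mathcal L_\kappa$ be the corresponding line bundle on $\check X$, trivialized over the open cell.

\begin{thm}\label{T:B}
\begin{itemize}
\item[(a)] The elements $q^\kappa\xi_\mu$ with $\mu^+\le\kappa$ form an $R$-basis of $\Gamma(Y,\mathcal L_\kappa)$. The module $\mathbf P$ is a ring. Its nonzero structure constants are exactly the nonzero three-point Gromov-Witten invariants of $X$, and they include those of every $X_J$.
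\item[(b)] There is an injective $R$-algebra homomorphism $\iota:\mathbf P\to F(\!(P^\vee)\!)$ such that
\[ \iota(\xi_\mu)=\sum_{\nu\preceq\mu}m_{\mu\nu}t^\nu,\qquad m_{\mu\mu}\ne0. \]
The coefficients $m_{\mu\nu}$ are determined by the root system, through the explicit recursions \eqref{eq:rec}--\eqref{eq:exchange}.
\end{itemize}
\end{thm}

When $\la\delta,\kappa\ra>0$, the indices $\mu$ in part (a) are the weights of the integrable $\check\g$-module of highest weight $\kappa$. In finite type the ring $\mathbf P$ is the equivariant homology of the affine Grassmannian \cite{LS}, and part (b) corresponds to expanding its Schubert classes in the classes of fixed points. Thus $\mathbf P$ is an algebraic model for the homology of the double affine Grassmannian of \cite{BF}. We do not construct that homology geometrically.

Polynomials in the level zero divisors span a subring $\QC_J$ of $\QH_T^*(X_J)$ whose product has no poles at $\delta=0$. Setting $\delta$ and the Weyl group invariants equal to zero gives a finite free $\C[q_j:j\notin J]$-algebra $\QH^*_\af(J)$. In untwisted type it deforms $\coh^*(K/K_J)$, where $K$ is the compact form of $G$ and $K_J$ is the subgroup of maximal rank with Dynkin diagram $J$. For $J=\emptyset$ it is the ring of \cite{MM}, and for $0\notin J$ it is a deformation of $\QH^*(G/P_J)$. The Peterson variety also has a limit $\cY^0$ at $\delta=0$, with strata $\cY^0_J$ which are explicit affine spaces of Lax matrices. The integrals of motion $H_1,\dots,H_n$ of the periodic Toda lattice of $\check\g$ are regular on $\cY^0$.

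\begin{thm}\label{T:C}
\begin{itemize}
\item[(a)] For each $J\subsetneq I$ there are isomorphisms
\[ \QC_J/(\delta)\simeq\cO(\cY^0_J),\qquad \QH^*_\af(J)\simeq\cO(\cY^0_J)/(H_1,\dots,H_n). \]
\item[(b)] The map $(q^c,H_1,\dots,H_n):\cY^0\to\bA^{n+1}$ is projective, and its general fibre is an abelian variety.
\end{itemize}
\end{thm}

For $J=\emptyset$ in untwisted type, part (a) is \cite[Theorem 1.3]{MM}; our proof does not use integrability of the quantum Toda lattice. The completion of Toda level sets to abelian varieties goes back to Adler and van Moerbeke \cite{AvM2}; see also \cite{AHvM}. Jin and Yun \cite{JY} construct a proper affine Toda system glued from the Toda systems of pseudo-Levi subgroups. What is new in Theorem \ref{T:C} is that the boundary strata are spectra of quantum cohomology rings. We include a proof of (b), since it follows quickly from our description of sections.

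The main idea is to compare two filtrations of $\QH_T^*(X)$ for each $i\in I$. One comes from counting dimensions in the $\PP^1$-bundle $X\to X_{\{i\}}$. In finite type it was introduced by Leung and Li \cite{LL}, and equivariantly by Huang and Li \cite{HL}. The other is the order of pole along the divisor $Y_{\{i\}}$. Theorem \ref{T:poles} says that the two agree, and the smoothness of $Y$ then gives control of all deeper strata. We also use Woodward's proof of the comparison formula \cite{Wo}. The charts of $Y$ are built from the families of Hessenberg varieties over Kostant slices studied in \cite{Ba,AC}.

\section{Preliminaries}

This section fixes notation and records the facts about affine flag manifolds that we need. Cohomology has complex coefficients, and all degrees are complex degrees.

\subsection{Affine root systems}
We follow \cite{Kac}. Let $Q^\vee$ be the coroot lattice, $Q^\vee_+$ its positive cone, and $|d|$ the height of $d$. The normalized invariant form gives an isomorphism $\flat:\h\to\h^*$ with $c^\flat=\delta$ and $(\alpha_i^\vee)^\flat=\epsilon_i\alpha_i$. Since $\delta$ is a positive combination of the $\alpha_i$ and vanishes on $Q^\vee$,
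\begin{equation}\label{eq:null}
d\in Q^\vee\text{ and }\la\alpha_i,d\ra\le0\text{ for all }i\quad\Longrightarrow\quad d\in\Z c.
\end{equation}
Put $V=\bigoplus\C\alpha_i$ and $S=\Sym V$. The group $W$ acts on $V/\C\delta$ through a finite Weyl group $W_0$. Let $p_1,\dots,p_n\in\Sym(V/\C\delta)$ be its homogeneous basic invariants. The tables of Coxeter and dual Coxeter numbers show that
\begin{equation}\label{eq:coxeter}
\deg p_k<2|c|.
\end{equation}

For $J\subsetneq I$ let $\Phi_J^+$ be the finite set of positive roots supported on $J$, and let $2\rho_J$ be their sum. Write $\bar d$ for the image of $d$ in $Q^\vee/Q_J^\vee$. We call $d$ \emph{$J$-minuscule} if $\la\alpha,d\ra\in\{0,-1\}$ for all $\alpha\in\Phi_J^+$. Each $\bar d$ has exactly one $J$-minuscule lift, because each coset of the coroot lattice of $\Phi_J$ contains exactly one antidominant minuscule or zero coweight. For such a lift put
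\[ J(d)=\{i\in J:\la\alpha_i,d\ra=0\},\qquad v_d=w_Jw_{J(d)}. \]
Then $\ell(v_d)=-\la2\rho_J,d\ra$.

\subsection{Thick flag manifolds}\label{ss:thick}
We refer to \cite{Ka}, \cite[\S 2]{KS} and \cite[\S 2]{BFG}. The scheme $X_J$ carries actions of the adjoint torus $T$ and of the negative pro-unipotent group $U^-$, and $\g$ acts on it by vector fields. Its $T$-fixed points are indexed by $W/W_J$, and it is covered by the $W$-translates of the open $U^-$-orbit. The projection $X\to X_J$ is a locally trivial bundle whose fibre is the flag manifold $L_J/B_J$ of the Levi subgroup.

Let $\Sigma\subset W$ be a finite lower set for the Bruhat order with $\Sigma W_J=\Sigma$. The charts indexed by $\Sigma$ cover a $U^-$-stable open set $\Omega_J\subset X_J$. Let $U_k\subset U^-$ be the normal subgroup given by roots of height below $-k$. For large $k$ it acts freely on $\Omega_J$, and
\[ Z_J=U_k\backslash\Omega_J \]
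is covered by finitely many finite dimensional $T$-modules. These charts are the nonvanishing loci of the extremal Pl\"ucker coordinates, which are $U_k$-invariant for large $k$. Hence $Z_J$ is smooth and quasi-projective. We call it an \emph{approximation} of $X_J$. The same $\Sigma$ and $k$ give approximations $Z_{J'}$ for $J'\subset J$, and a flag bundle $\pi:Z=Z_\emptyset\to Z_J$.

\subsection{Equivariant cohomology}
We identify classes on $X$ with functions $W\to F$ by restricting to fixed points \cite[Ch.~11]{Ku}. Classes on $X_J$ are the right $W_J$-invariant functions, and $\coh_T^*(X_J)=\bigoplus_{w\in W^J}S\sigma^w$. We have $\sigma^w(v)=0$ unless $w\le v$, and $\sigma^w(w)\ne0$. For $\lambda\in\h^*$ and $i\in I$ define
\[ x_\lambda(w)=w\lambda,\qquad (D_i\gamma)(w)=\frac{\gamma(ws_i)-\gamma(w)}{w\alpha_i}. \]
Then $D_i\sigma^w$ is $\sigma^{ws_i}$ if $ws_i<w$, and $0$ otherwise. Reduced words define operators $D_w$. The coefficient of $\sigma^w$ in $\gamma$ is $(D_w\gamma)(1)$, and $D_{w_J}=\pi^*\pi_*$. The Chevalley formula reads
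\begin{equation}\label{eq:clchev}
x_\lambda\sigma^w=(w\lambda)\sigma^w-\sum_{\ell(ws_\alpha)=\ell(w)+1}\la\lambda,\alpha^\vee\ra\sigma^{ws_\alpha}.
\end{equation}
In particular $x_\lambda=\lambda-\sum\la\lambda,\alpha_i^\vee\ra\sigma^{s_i}$, and $x_\delta=\delta$.

Let $\sC=\C[x_\lambda:\lambda\in V]\simeq\Sym V$ and $\sC_J=\sC^{W_J}$. Each $\sC_J$ is a polynomial ring in $n+1$ variables. The operators $D_i$ preserve $\sC$ and lower degrees by one. The next lemma is a variant of results in \cite{KS}.

\begin{lemma}\label{L:borel}
The product map $R\otimes_{\C[\delta]}\sC_J\to R\otimes_S\coh_T^*(X_J)$ is an isomorphism.
\end{lemma}

\begin{proof}
By taking invariants we may assume $J=\emptyset$. The translations in $W$ act by $\lambda\mapsto\lambda-\la\lambda,\beta\ra\delta$, where $\beta$ runs over a lattice spanning $(V/\C\delta)^*$. A lattice is Zariski dense, so the map is injective.

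Lift each $p_k$ to a homogeneous element of $S$, and let $p_k(x)\in\sC$ be the corresponding class. Every $D_ip_k(x)$ is divisible by $\delta$. Therefore $y_k=(p_k(x)-p_k)/\delta$ lies in $\coh_T^*(X)$, and we get a graded homomorphism
\[ E=(S\otimes_{\C[\delta]}\sC)[y_1,\dots,y_n]/(\delta y_k-p_k(x)+p_k)\longrightarrow\coh_T^*(X). \]
The relations and the $\alpha_i$ together form a regular sequence. So $E$ is free over $S$, and a homogeneous basis has generating series
\[ \prod_{k=1}^n\frac{1-t^{\deg p_k}}{(1-t)(1-t^{\deg p_k-1})}. \]
By Bott's formula \cite[\S 8.9]{Hu} this equals $\sum_{w\in W}t^{\ell(w)}$. The homomorphism is injective, because $E$ is torsion free and the map is injective after inverting $\delta$. Hence it is bijective.
\end{proof}

\section{Gromov-Witten invariants of affine flag manifolds}\label{s:gw}

In this section we define the quantum product. In genus zero, stable maps to $X_J$ are seen exactly by the approximations $Z_J$, so only finite dimensional Gromov-Witten theory is needed. The degree of a curve in $Z_J$ is the element of $Q^\vee/Q_J^\vee$ given by its intersection numbers with the Schubert divisors.

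\begin{lemma}\label{L:convex}
(a) A map from a genus zero curve to $Z_J$ lifts to $\Omega_J$, and the lift is determined by its value at one point. The same holds in families.

(b) The stack $\Mb_{0,m}(Z_J,d)$ is smooth of the expected dimension, maps with irreducible domain are dense in it, and each evaluation map is smooth.

(c) The complete irreducible $T$-stable curves in $Z_J$ are the root curves. Such a curve joins $w$ to $ws_\alpha$ and has degree $\overline{\alpha^\vee}$.
\end{lemma}

\begin{proof}
The group $U_k$ is a limit of iterated extensions of $\mathbb G_a$, and a genus zero curve has $H^0(\cO)=\C$ and $H^1(\cO)=0$. This proves (a). The vector fields from $\g$ generate the pullback of $TZ_J$ to $\Omega_J$. By (a), the pullback of $TZ_J$ to any genus zero curve is globally generated, and (b) follows as in \cite{FP}.

For (c), work in the chart at a fixed point of the curve. The curve lies in a sum of weight spaces with proportional weights. If these are real roots, the sum is one root line. The imaginary weights at every fixed point are negative multiples of $\delta$. They cannot occur, since the normalization of the curve has opposite weights at its two fixed points.
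\end{proof}

\begin{defn}
For $\gamma_1,\dots,\gamma_m\in\Fun(W/W_J,F)$ and a fixed point $w$, put
\[ \la\gamma_1,\dots,\gamma_m\ra_d(w)=\int_{\ev_0^{-1}(w)}\ev_1^*\gamma_1\cdots\ev_m^*\gamma_m\ \in F. \]
Here $\ev_0^{-1}(w)\subset\Mb_{0,m+1}(Z_J,d)$, the approximation is large, and the integral is defined by $T$-localization. The \emph{quantum product} on $\widehat{\QH}_J=\Fun(W/W_J,F)[[q_j:j\notin J]]$ is
\[ \gamma_1\star\gamma_2=\sum_dq^d\la\gamma_1,\gamma_2\ra_d. \]
Its structure constants in the Schubert basis are the \emph{three-point Gromov-Witten invariants} of $X_J$.
\end{defn}

Only finitely many root curves of bounded degree pass through a fixed point. So the fixed locus in $\ev_0^{-1}(w)$ is proper, and it does not change once $\Sigma$ is large. By Lemma \ref{L:convex}(a), the stack $\ev_0^{-1}(w)$ does not depend on $k$. The definition is therefore independent of choices. Each value $\la\gamma_1,\dots,\gamma_m\ra_d(w)$ involves only finitely many values of the $\gamma_i$.

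\begin{prop}
The product $\star$ is commutative and associative, with unit $1$. For $J=\emptyset$ and $d\ne0$ put $A_d\gamma=\la\gamma\ra_d$. Then $A_d1=0$ and
\begin{equation}\label{eq:divisor}
x_\lambda\star\gamma=x_\lambda\gamma-\sum_{d\ne0}\la\lambda,d\ra q^dA_d\gamma\qquad(\lambda\in\h^*).
\end{equation}
\end{prop}

\begin{proof}
In a given degree and at a given fixed point, each assertion is an identity in the localized Gromov-Witten theory of one large approximation. There it is the WDVV equation, the fundamental class axiom or the divisor axiom. These hold for smooth quasi-projective targets with proper fixed loci of stable maps; cf.~\cite[\S 1]{BG}. Indeed, the forgetful and gluing maps in their proofs are proper, and localized integration commutes with proper push-forward.
\end{proof}

\section{A filtration and the quantum Chevalley formula}

Here we compare stable maps to $Z$ and to $Z_J$. We first obtain a vanishing statement, and we then use it to compute the product by level zero divisors.

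\subsection{The filtration}
Fix $J\subsetneq I$. By a \emph{polynomial} we mean here a polynomial in the classes $x_\alpha$, $\alpha\in\Phi_J^+$. For $\gamma\in\Fun(W,F)$, write $\ord_J\gamma\le k$ if $\gamma$ is a sum of $W_J$-invariant functions times polynomials of degree at most $k$. For $k<0$ this means $\gamma=0$. By the Leray-Hirsch theorem and Poincar\'e duality on $L_J/B_J$, each of the following is equivalent to $\ord_J\gamma\le k$:
\begin{itemize}
\item $D_v\gamma=0$ for all $v\in W_J$ with $\ell(v)>k$;
\item $\pi_*(P\gamma)=0$ for all polynomials $P$ of degree less than $\ell(w_J)-k$.
\end{itemize}
Define $\deg_J\sum q^d\gamma_d=\max_d\,(\la2\rho_J,d\ra+\ord_J\gamma_d)$. By the first criterion, the $\deg_J$ of a combination of the elements $q^d\sigma^w$ is the largest $\deg_J$ of its terms, and
\begin{equation}\label{eq:degJ}
\deg_J(q^d\sigma^w)=\sum_{\alpha\in\Phi_J^+}\bigl(\la\alpha,d\ra+[w\alpha<0]\bigr).
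\end{equation}
The bracket is $1$ if the condition holds and $0$ otherwise. For $J=\{i\}$ we write $\ord_i$ and $\deg_i$. Note that $\ord_i\gamma\le1$ for all $\gamma$.

If $m\ge2$ or $\bar d\ne0$, composing with $\pi$ and stabilizing gives a proper map
\[ \Pi:\Mb_{0,m+1}(Z,d)\to\Mb_{0,m+1}(Z_J,\bar d). \]
By Lemma \ref{L:convex}(b), the dimensions of its source and target differ by $\ell(w_J)+\la2\rho_J,d\ra$.

\begin{lemma}\label{L:order}
If $m=2$, or if $m=1$ and $\bar d\ne0$, then
\[ \ord_J\la\gamma_1,\dots,\gamma_m\ra_d\le\sum_k\ord_J\gamma_k-\la2\rho_J,d\ra. \]
In particular $\deg_J(b\star b')\le\deg_Jb+\deg_Jb'$.
\end{lemma}

\begin{proof}
We may assume $\gamma_k=P_k\,\pi^*\gamma_k'$ with $P_k$ a homogeneous polynomial. For a homogeneous polynomial $P_0$, the projection formula gives
\begin{equation}\label{eq:proj}
\pi_*\bigl(P_0\la\gamma_1,\dots,\gamma_m\ra_d\bigr)=(\ev_0)_*\Bigl(\theta\prod_{k\ge1}\ev_k^*\gamma_k'\Bigr),\qquad\theta=\Pi_*\prod_{k\ge0}\ev_k^*P_k.
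\end{equation}
Since $\Pi$ is proper, $\theta$ is a class in non-localized equivariant cohomology. Its degree is $\sum_{k\ge0}\deg P_k-\ell(w_J)-\la2\rho_J,d\ra$, so it vanishes when this number is negative. Now apply the second criterion above.
\end{proof}

The next lemma describes the general fibre of $\Pi$. The argument is Woodward's \cite{Wo}.

\begin{lemma}\label{L:generic}
Let $d$ be $J$-minuscule, and let $g:\PP^1\to Z_J$ be a general point of a component of $\Mb_{0,m+1}(Z_J,\bar d)$. Then the flag bundle $g^*Z$ has splitting type $d$. The map $\ev_0$ identifies $\Pi^{-1}(g)$ with a fibre of $Z\to Z_{J(d)}$.
\end{lemma}

\begin{proof}
By Grothendieck's theorem, $g^*Z$ comes from an antidominant cocharacter. The corresponding section has a degree $d'$ with $\bar d'=\bar d$ and $\la\alpha,d'\ra\le0$ on $\Phi_J^+$. Let $J'=\{i\in J:\la\alpha_i,d'\ra=0\}$. A section of degree $d'$ gives a line subbundle of maximal degree in each associated irreducible representation. So these sections are the refinements of the canonical parabolic reduction, and they form a copy of $L_{J'}/B_{J'}$. Since $g$ is general, a comparison of dimensions gives
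\[ \ell(w_{J'})\le\ell(w_J)+\la2\rho_J,d'\ra=\ell(w_{J'})+\sum_{\alpha\in\Phi_J^+\setminus\Phi_{J'}^+}(1+\la\alpha,d'\ra). \]
Hence $d'$ is $J$-minuscule, and $d'=d$. Maps with irreducible domain are dense in a general fibre of $\Pi$. Here they form a complete variety, so they fill the fibre.
\end{proof}

\subsection{The Chevalley formula}
As in \cite{MM}, let $\tilde\Phi$ be the set of positive real roots $\alpha$ with $\ell(s_\alpha)=2|\alpha^\vee|-1$.

\begin{prop}\label{P:chev}
Let $d\notin\Z c$. Then $A_d=D_{s_\alpha}$ if $d=\alpha^\vee$ with $\alpha\in\tilde\Phi$, and $A_d=0$ otherwise. Consequently
\begin{equation}\label{eq:chev}
x_\lambda\star\gamma=x_\lambda\gamma-\sum_{\alpha\in\tilde\Phi}\la\lambda,\alpha^\vee\ra q^{\alpha^\vee}D_{s_\alpha}\gamma\qquad(\lambda\in V).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:null} there is an $i$ with $\la\alpha_i,d\ra>0$. Take $J=\{i\}$. If $d=\alpha_i^\vee$, then $\Mb_{0,2}(Z,d)=Z\times_{Z_J}Z$ and $A_d=D_i$. If $d=k\alpha_i^\vee$ with $k\ge2$, then $\la x_{\alpha_i},\gamma\ra_d=0$ by Lemma \ref{L:order}, so $A_d=0$. If $\bar d\ne0$ and $\la\alpha_i,d\ra\ge2$, the same lemma gives $A_d=0$.

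Suppose that $\bar d\ne0$ and $\la\alpha_i,d\ra=1$. Then $s_id=d-\alpha_i^\vee$ is $J$-minuscule. By Lemma \ref{L:generic}, the surface $g^*Z$ is the blowup of $\PP^2$ at a point. It has one section of square $-1$, and one section of square $1$ through two general points. Thus the proper maps
\[ \Mb_{0,2}(Z,s_id)\to\Mb_{0,2}(Z_J,\bar d),\qquad \Mb_{0,2}(Z,d)\to Z\times_{Z_J}\Mb_{0,2}(Z_J,\bar d)\times_{Z_J}Z \]
have degree one over every component. If $\bar A$ is the operator $\la\,\cdot\,\ra_{\bar d}$ of $X_J$, then $\pi_*A_{s_id}\pi^*=\bar A$ and $A_d=\pi^*\bar A\pi_*$. Therefore
\[ A_d=D_iA_{s_id}D_i. \]

Since $s_id\notin\Z c$, we can use induction on $|d|$. If $A_d\ne0$, then $d$ is a real coroot $\alpha^\vee$ and $A_d$ is the product of the $D_j$ along a word of length $2|d|-1$ for $s_\alpha$. This word must be reduced, so $\alpha\in\tilde\Phi$ and $A_d=D_{s_\alpha}$. For the converse, induction on height shows that $\ell(s_\beta)\le2|\beta^\vee|-1$ for all positive real roots $\beta$. If $\alpha\in\tilde\Phi$ is not simple and $\la\alpha_i,\alpha^\vee\ra>0$, this bound for $\beta=s_i\alpha$ forces $\la\alpha_i,\alpha^\vee\ra=1$ and $s_i\alpha\in\tilde\Phi$. The recursion then gives $A_{\alpha^\vee}=D_{s_\alpha}$. Finally, \eqref{eq:chev} follows from \eqref{eq:divisor}, since $V$ annihilates $c$.
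\end{proof}

\begin{cor}\label{C:poly}
The space $\QC=\sC[q_0,\dots,q_n]$ is closed under $\star$. It is the graded polynomial ring on the $x_{\alpha_i}$, of degree $1$, and the $q_i$, of degree $2$. The module $\QH_T^*(X)=R\otimes_{\C[\delta]}\QC$ is closed under $\star$.
\end{cor}

\begin{proof}
By \eqref{eq:chev}, a quantum monomial in the $x_{\alpha_i}$ is homogeneous, and it equals the ordinary monomial plus terms of lower degree in $x$. So the quantum monomials form a $\C[q]$-basis of $\QC$. The last statement follows from Lemma \ref{L:borel}.
\end{proof}

\section{The ring homomorphism $\psi_J$}\label{s:psi}

The aim of this section is to express the quantum cohomology of $X_J$ as a subquotient of that of $X$. Put
\[ \cB_J=\{b\in\QH_T^*(X)[q^{-1}]:\deg_ib\le0\text{ for all }i\in J\},\qquad \cI_J=\{b\in\cB_J:\deg_Jb<0\}. \]
Both are spanned by elements $q^d\sigma^w$. If $q^d\sigma^w\in\cB_J$, then $\la\alpha_i,d\ra\le0$ for $i\in J$, and $w\alpha_i>0$ whenever $\la\alpha_i,d\ra=0$. So every summand in \eqref{eq:degJ} is at most $0$. All summands vanish exactly when $d$ is $J$-minuscule and $w\in W^Jv_d$. By Lemma \ref{L:order}, $\cB_J$ is a ring and $\cI_J$ is an ideal. Define an $R$-linear bijection
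\[ \psi_J:\cB_J/\cI_J\to\QH_T^*(X_J)[q^{-1}],\qquad q^d\sigma^{wv_d}\mapsto q^{\bar d}\sigma^w\quad(w\in W^J). \]
Equivalently, $\psi_J(q^d\gamma)$ is $q^{\bar d}D_{v_d}\gamma$ if $d$ is $J$-minuscule, and $0$ otherwise.

We will use the Seidel product formula \cite[Theorem 1]{CMP} in the following form. In the non-equivariant quantum cohomology of $L_J/B_J$, the product of $\sigma^{v_d}$ with a Schubert class is a single term $q^e\sigma^v$ with coefficient $1$.

\begin{prop}\label{P:psi}
The map $\psi_J$ is multiplicative. In particular $\QH_T^*(X_J)$ is closed under $\star$, and its structure constants are among those of $\QH_T^*(X)$.
\end{prop}

\begin{proof}
For each $J$-minuscule $d$ choose homogeneous polynomials $P_d$ and $P_d'$ such that $P_d$ is $W_{J(d)}$-invariant, $D_{v_d}P_d=1$ and $D_{w_{J(d)}}P_d'=1$. Put $\mathsf s_d=q^dP_d\in\cB_J$. For $W_J$-invariant $\gamma$ we have $\psi_J(\gamma\mathsf s_d)=q^{\bar d}\gamma$, so the ordinary products $\gamma\mathsf s_d$ span $\cB_J/\cI_J$. For $W_{J(d)}$-invariant $\gamma$ we have $D_{v_d}\gamma=\pi_*(P_d'\gamma)$.

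Let $\gamma_1,\gamma_2$ be $W_J$-invariant. By \eqref{eq:proj},
\[ \psi_J(\gamma_1\mathsf s_{d_1}\star\gamma_2\mathsf s_{d_2})=\sum_{d_0}q^{\bar d_0}(\ev_0)_*(\theta_{d_0}\ev_1^*\gamma_1\ev_2^*\gamma_2). \]
Here $d_0$ runs over $J$-minuscule elements, the curves have degree $e=d_0-d_1-d_2$, and
\[ \theta_{d_0}=\Pi_*(\ev_0^*P'_{d_0}\ev_1^*P_{d_1}\ev_2^*P_{d_2}). \]
Since $\ell(v_d)=-\la2\rho_J,d\ra$, the class $\theta_{d_0}$ has degree zero. It is thus a locally constant function on $\Mb_{0,3}(Z_J,\bar e)$. We consider two cases.

\emph{Case 1: $d_1=d_2=0$.} Lemma \ref{L:generic} gives $\theta_{d_0}=1$. Therefore $\psi_J(\gamma_1\star\gamma_2)$ is the quantum product of $\gamma_1$ and $\gamma_2$ on $X_J$.

\emph{Case 2: $\gamma_2=1$.} If $\bar e\ne0$, the integrand is pulled back along the map forgetting the point $2$, so the term vanishes. If $\bar e=0$, the curves lie in fibres of $\pi$, and $\theta_{d_0}$ is the coefficient of $q^e\sigma^{v_{d_0}}$ in the product $\sigma^{v_{d_1}}\star\sigma^{v_{d_2}}$ on $L_J/B_J$. This product is a single term $q^{e'}\sigma^v$. Lemma \ref{L:order} holds for $L_J/B_J$ with the same proof, so $q^{d_1+d_2+e'}\sigma^v$ lies in $\cB_J$. By homogeneity its $\deg_J$ is $0$. Hence it equals $q^{d_0}\sigma^{v_{d_0}}$, and $\theta_{d_0}=1$. We conclude that $\psi_J(b\star\mathsf s_d)=q^{\bar d}\psi_J(b)$ for all $b\in\cB_J$.

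By Case 2, $\gamma\mathsf s_d\equiv\gamma\star\mathsf s_d$ modulo $\cI_J$. The two cases and associativity now prove the claim.
\end{proof}

\begin{cor}\label{C:polyJ}
The space $\QC_J=\sC_J[q_j:j\notin J]$ is closed under $\star$, and $\QH_T^*(X_J)=R\otimes_{\C[\delta]}\QC_J$. The ring $\QC_J$ is graded, with $\deg q_j=2-\la2\rho_J,\alpha_j^\vee\ra>0$. It is the polynomial ring on the $q_j$ and any homogeneous lifts of basic invariants in $\sC_J$.
\end{cor}

\begin{proof}
Closure and homogeneity follow from Corollary \ref{C:poly} and the formula for $\psi_J$. The ring is free over $\C[q_j]$ and reduces to $\sC_J$ modulo the $q_j$. The graded Nakayama lemma gives the last assertion.
\end{proof}

\section{The affine Peterson variety}\label{s:peterson}

We now turn to the dual side. We describe $Y$ in explicit charts, and at the same time we extend it across $\delta=0$.

The algebra $\check\g$ has Cartan subalgebra $\h^*$, simple roots $\alpha_i^\vee$, and $[e_i,f_i]=\alpha_i$. Let $\fk$ be its quotient by the center $\C\delta$, completed in the positive direction, with Borel subalgebras $\fb$ and $\fb_-$. The map $\flat$ identifies $V^*=\h/\C c$ with the Cartan subalgebra of $\fk$. The function $x^\flat\mapsto\delta(x)$ extends to a character of $\fk$, again denoted $\delta$. Its kernel $\fk'$ is a possibly twisted loop algebra. Put $\fm=\fb_-\oplus\bigoplus\C e_i$ and
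\[ \mathcal Z=\{(\varphi,go)\in(f+\fb)\times\check X:\Ad(g^{-1})\varphi\in\fm\}. \]
The condition says that the vector field of $\varphi$ at $go$ lies in the span of the fibres of the $n+1$ standard $\PP^1$-fibrations. The coefficient $\varphi_i$ of $e_i$ in $\Ad(g^{-1})\varphi$ is a section of a line bundle on $\mathcal Z$.

For $J\subsetneq I$ let $\check L_J$ be the dual Levi group, $\fl_J\subset\fk$ its Lie algebra, and $N_J=N\cap\check L_J$. Write $f=f_J+f^J$, where $f_J$ collects the terms with $i\in J$. By Kostant's theorem \cite[\S 1]{Ko1} there is an affine subspace $\cS_J\subset f_J+\fb\cap\fl_J$, stable under translation by the center of $\fl_J$, with the following properties. The maps $N_J\times\cS_J\to f_J+\fb\cap\fl_J$ and $\cS_J\to\Spec\sC_J$ are isomorphisms, and the map $\check L_J\times\cS_J\to\fl_J$ is smooth.

\begin{prop}\label{P:charts}
The quotient $\cY=N\backslash\mathcal Z$ is a scheme of finite type, and $\delta:\cY\to\bA^1$ is smooth of relative dimension $2n+1$. The cells $N\dot w_Jo$, $J\subsetneq I$, cut out a stratification of $\cY$ by the affine spaces
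\begin{equation}\label{eq:stratum}
\cY_J=\Bigl\{f^J+\eta+\sum_{j\notin J}z_j\Ad(\dot w_J)e_j:\ \eta\in\cS_J,\ z_j\in\C\Bigr\}.
\end{equation}
The stratum $\cY_J$ has codimension $|J|$ in each fibre of $\delta$, and $\cY_{\le J}=\bigcup_{J'\subset J}\cY_{J'}$ is open.
\end{prop}

\begin{proof}
Suppose $(\varphi,\dot wo)\in\mathcal Z$. Every $f_i$ occurs in $\varphi$, so each $w^{-1}\alpha_i^\vee$ is either positive or the negative of a simple coroot. Let $J\subsetneq I$ be the set of $i$ for which it is negative. Then $w^{-1}w_J\alpha_i^\vee>0$ for $i\in J$. For $j\notin J$, the coroot $w^{-1}w_J\alpha_j^\vee$ differs from $w^{-1}\alpha_j^\vee>0$ by a combination of the simple coroots $-w^{-1}\alpha_i^\vee$, $i\in J$. Since $w^{-1}\alpha_j^\vee$ is not in their span, this coroot is positive too. Hence $w=w_J$.

The open set $\bigcup_{w\in W_J}N\dot wo$ is isomorphic to $N\times^{N_J}\check L_Jo$. For $g\in\check L_J$, decompose $\fk$ under the center of $\fl_J$. We find that $(\varphi,go)\in\mathcal Z$ if and only if
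\begin{equation}\label{eq:chart}
\varphi=f^J+\eta+\sum_{j\notin J}\mathbf z_j,\qquad\eta\in(f_J+\fb\cap\fl_J)\cap\Ad(g)\fm,\qquad\mathbf z_j\in\Ad(g)\C e_j.
\end{equation}
The group $N_J$ fixes $f^J$. By Kostant's theorem, the part of $\mathcal Z$ over our open set is $N\times\cY_{\le J}$, where $\cY_{\le J}$ consists of the data \eqref{eq:chart} with $\eta\in\cS_J$. These quotients glue to a scheme $\cY$.

The scheme $\cY_{\le J}$ is a vector bundle of rank $n+1-|J|$ over
\[ \cS_J\times_{\fl_J}\{(\eta,go)\in\fl_J\times\check L_Jo:\eta\in\Ad(g)\fm\}. \]
The second factor is smooth of dimension $\dim\fl_J+|J|$, and it maps equivariantly to $\fl_J$. As $\check L_J\times\cS_J\to\fl_J$ is smooth, the fibre product is smooth of dimension $n+1+|J|$. The center of $\fl_J$ is a direct factor, and $\delta$ is a nonzero linear function on it. So $\delta$ is smooth. For $g=\dot w_J$ the condition on $\eta$ holds automatically, which gives \eqref{eq:stratum}.
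\end{proof}

The open stratum consists of the Toda Lax elements
\begin{equation}\label{eq:lax}
\varphi(x,q)=f+x^\flat-\sum_{i\in I}\epsilon_iq_ie_i,\qquad x\in V^*.
\end{equation}
It is dense in every fibre of $\delta$, by the dimension count. The $i$-th Schubert divisor of $\check X$ cuts out a Cartier divisor $\Theta_i$ supported on $\bigcup_{J\ni i}\cY_J$. Its support has pure codimension one, so it is the closure of $\cY_{\{i\}}$. The same holds in each fibre of $\delta$.

\begin{prop}\label{P:gauge}
The map $(a,y)\mapsto(a,[f+a^\flat,y])$ is an isomorphism $Y\simeq\Spec R\times_{\bA^1}\cY$.
\end{prop}

\begin{proof}
It suffices to show, over any $\C$-algebra, that $N$ acts simply transitively on the elements $\varphi\in f+\fb$ with a given invertible value $\delta(\varphi)$. We use the argument of Drinfeld and Sokolov \cite{DS}. Let $\rho$ be the Cartan element defining the principal grading. Then $\varphi\in f+b\rho+\fk'_{\ge0}$, where $b=\delta(\varphi)/|c|$. By \cite[\S\S 14.3--14.4]{Kac}, $\fk'$ is the graded direct sum of $\mathfrak s=\ker\ad f$ and $\mathfrak r=\operatorname{im}\ad f$. Moreover $\mathfrak s$ is abelian, $\mathfrak s_0=0$, and $\ad f:\mathfrak r_{k+1}\to\mathfrak r_k$ is bijective.

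Solving degree by degree, we find a unique $r\in\mathfrak r_{>0}$ such that $e^{\ad r}\varphi=f+b\rho+s$ with $s\in\mathfrak s_{>0}$. For $s'=\sum s'_k\in\mathfrak s_{>0}$ we have
\[ e^{\ad s'}(f+b\rho+s)=f+b\rho+s-b\sum_kks'_k, \]
so a unique $s'$ removes $s$. Every element of $N$ is uniquely of the form $e^{s'}e^r$. Hence exactly one element of $N$ carries $\varphi$ to $f+b\rho$.
\end{proof}

Propositions \ref{P:charts} and \ref{P:gauge} prove Theorem \ref{T:A}(a). We need three facts about functions in the charts. Let $\cY^\circ$ be the open set where all $\varphi_i$ are nonzero. Its intersection $\cY_J^\circ$ with $\cY_J$ is given by $z_j\ne0$ for all $j\notin J$.

\begin{lemma}\label{L:functions}
(a) A homogeneous $p\in\sC_J$ defines a regular function $\tilde p=p(\eta)$ on $\cY_{\le J}$. On $\cY_\emptyset$ it is a homogeneous polynomial in $x$ and $q$, equal to $p(x)$ modulo $q$.

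(b) If $\la\alpha_i,d\ra=0$ for all $i\in J$, then $q^d$ is regular along $\cY_J^\circ$. It restricts there to a nonzero constant times $\prod_{j\notin J}z_j^{d_j}$.

(c) Fix $i\in I$. Put $h=\alpha_i(x)$, $u=h^2-4q_i$ and $m_j=-\la\alpha_i,\alpha_j^\vee\ra$. Let $\mathsf A$ be the polynomial ring generated by $u$ and the functions $\lambda(x)$ with $\lambda\in V$ and $\la\lambda,\alpha_i^\vee\ra=0$. Then
\[ \Spec\mathsf A[h^{-1},\,q_jh^{m_j}:j\ne i] \]
is an open neighborhood of $\cY_{\{i\}}$, and $\Theta_i$ is defined in it by $h^{-1}=0$.
\end{lemma}

\begin{proof}
For (a), extend $p$ to an invariant polynomial on $\fl_J$. On $\cY_\emptyset$ we evaluate it at $f_J+x^\flat-\sum_{i\in J}\epsilon_iq_ie_i$. Conjugation by the principal cocharacter gives homogeneity and the value at $q=0$.

For (b), choose $g$ in \eqref{eq:chart} inside the derived group of $\check L_J$. The character $d$ is trivial on the torus of that group. So $\prod_i\varphi_i^{d_i}$ is a well defined $N_J$-invariant rational function. At $g=1$ it is a nonzero multiple of $q^d$. At $g=\dot w_J$ we have $\varphi_j=z_j$ for $j\notin J$, and $\varphi_i$ is a nonzero constant for $i\in J$.

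For (c), let $J=\{i\}$. Then $\fl_J\subset\fm$, so $\cY_{\le J}$ is a sum of line bundles over $\cS_J\times\PP^1$. The $\mathfrak{sl}_2$-component of \eqref{eq:lax} is
\[ \epsilon_i\begin{pmatrix}h/2&-q_i\\1&-h/2\end{pmatrix}, \]
and $\exp(-he_i/2)$ conjugates it into the Kostant slice. Thus $\cO(\cS_J)=\mathsf A$, and $h$ is the coordinate on $\PP^1$, with $\Theta_i$ at infinity. Also $\mathbf z_j=-\epsilon_jq_j\exp(-\tfrac h2\ad e_i)e_j$. The vector $\exp(-\tfrac h2\ad e_i)e_j$ has degree exactly $m_j$ in $h$, so $q_jh^{m_j}$ is a fibre coordinate near infinity.
\end{proof}

\section{Poles of Schubert classes: proof of Theorem \ref{T:A}}\label{s:poles}

In this section we bring the two sides together. By Corollary \ref{C:poly} we may identify $(\QC,\star)$ with $\cO(\cY_\emptyset)$, sending $x_\lambda$ to $\lambda(x)$ and $q_i$ to $q_i$. Let $\Bbbk$ be one of the rings $\C[\delta]$, $R$ and $\C[\delta]/(\delta)$. The base change $\cY_\Bbbk$ is respectively $\cY$, $Y$ and the fibre $\cY^0=\delta^{-1}(0)$. An element of $\Bbbk\otimes\QC[q^{-1}]$ is a finite sum $\sum q^d\gamma_d$ with $\gamma_d\in\Bbbk\otimes\sC$. Its $\deg_i$ is defined as before, where $\ord_i\gamma\le0$ means $D_i\gamma=0$.

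\begin{thm}\label{T:poles}
For nonzero $b\in\Bbbk\otimes\QC[q^{-1}]$, the order of the pole of $b$ along $\Theta_i\subset\cY_\Bbbk$ equals $\deg_ib$.
\end{thm}

\begin{proof}
We use the notation of Lemma \ref{L:functions}(c), so that $h=x_{\alpha_i}$ and $u=h\star h-4q_i$. The elements $q^dh^e$, with $d\in Q^\vee$ and $e\in\{0,1\}$, form an $\mathsf A$-basis of $\QC[q^{-1}]$. Let $G_k$ be the $\mathsf A$-span of those with $\la\alpha_i,d\ra+e\le k$. We show that both filtrations equal $\Bbbk\otimes G_k$.

By \eqref{eq:chev},
\[ u=x_{\alpha_i}^2+\sum_{j\ne i}m_j^2q_j, \]
where the square is the ordinary one. Hence the generators of $\mathsf A$ have $\deg_i\le0$, and Lemma \ref{L:order} gives $G_k\subset\{\deg_i\le k\}$. Conversely, $\{\deg_i\le k\}$ is spanned by ordinary products $q^dP x_{\alpha_i}^e$ with $\la\alpha_i,d\ra+e\le k$. Here $P$ is a monomial in $x_{\alpha_i}^2$ and the $x_\lambda$ with $\la\lambda,\alpha_i^\vee\ra=0$. Replace $x_{\alpha_i}^2$ by $u$ and all products by quantum products. The result lies in $G_k$, and the difference has $\deg_i\le k$ and lower degree in $x$. By induction $G_k=\{\deg_i\le k\}$. This equality survives base change, because $\sC=\sC_{\{i\}}\oplus\sC_{\{i\}}x_{\alpha_i}$.

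Now compute with functions on $\cY_\Bbbk$. Since $q_i=(h^2-u)/4$,
\[ q^dh^e=h^{\la\alpha_i,d\ra+e}\Bigl(\frac{1-uh^{-2}}4\Bigr)^{d_i}\prod_{j\ne i}(q_jh^{m_j})^{d_j}. \]
By Lemma \ref{L:functions}(c), this has a pole of order $\la\alpha_i,d\ra+e$. For a fixed pole order, the exponents $(d_j)_{j\ne i}$ determine $(d,e)$. So the leading coefficients are linearly independent over $\Bbbk\otimes\mathsf A$, and no cancellation can occur.
\end{proof}

The scheme $\cY_\Bbbk$ is smooth, and the strata with $|J|\ge2$ have codimension at least two. Therefore
\begin{equation}\label{eq:sections}
\Gamma\Bigl(\cY_\Bbbk,\cO\bigl(\textstyle\sum k_i\Theta_i\bigr)\Bigr)=\{b\in\Bbbk\otimes\QC:\deg_ib\le k_i\text{ for all }i\}.
\end{equation}
For the same reason $\cB_J$ is the ring of regular functions on $Y^\circ_{\le J}$, the base change to $R$ of $\cY^\circ\cap\cY_{\le J}$.

\begin{proof}[Proof of Theorem \ref{T:A}]
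It remains to prove (b) and (c). Consider the restriction map $\cB_J\to\cO(Y_J^\circ)$. We claim that it kills $\cI_J$. If $b\in\cI_J$, then the $m$-th power of $b$ has $\deg_J\le-m$. For large $m$, each of its terms $q^d\sigma^w$ satisfies $\la\alpha_i,d\ra\le-2$ for some $i\in J$. Such a term is regular on $Y^\circ_{\le J}$, and by Theorem \ref{T:poles} it vanishes on $\Theta_i\supset Y_J$. Since $Y_J$ is reduced, the claim follows. Proposition \ref{P:psi} now gives an $R$-algebra homomorphism
\[ r_J:\QH_T^*(X_J)[q^{-1}]\to\cO(Y_J^\circ),\qquad r_J(\psi_J(b))=b|_{Y_J^\circ}. \]

Let $j\notin J$. For some $m>0$ there is a $d\in m\alpha_j^\vee+Q_J^\vee$ orthogonal to $\Phi_J^+$. By Lemma \ref{L:functions}(b), $r_J(q_j)^m$ is a nonzero constant times $z_j^m$. So $r_J(q_j)$ is a nonzero constant times $z_j$.

Next let $p$ run over basic invariants in $\sC_J$. By Lemma \ref{L:functions}(a), $\tilde p\in\QC\cap\cB_J$, and $\psi_J(\tilde p)\in\QC_J$ is a homogeneous lift of $p$. Its image under $r_J$ is $p(\eta)$. By Corollary \ref{C:polyJ} and \eqref{eq:stratum}, $r_J$ takes a set of polynomial generators of $\QC_J$ to a system of coordinates on $\cY_J$. Hence it restricts to an isomorphism
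\begin{equation}\label{eq:integral}
\QC_J\simeq\cO(\cY_J).
\end{equation}
Base change to $R$ proves (b). For $w\in W^J$, Theorem \ref{T:poles} shows that $\sigma^w$ has no pole along $\Theta_i$ for $i\in J$. So it is regular on $Y_{\le J}$. Since $\psi_J(\sigma^w)=\sigma^w$, this proves (c).
\end{proof}

\section{The Toda flow: proof of Theorem \ref{T:B}}

Part (a) follows directly from the previous section. For part (b) we will diagonalize the Toda vector field on $\mathbf P$.

\begin{proof}[Proof of Theorem \ref{T:B}(a)]
The bundle $\mathcal L_\kappa$ restricts to $\cO(\sum\la\alpha_i,\kappa\ra\Theta_i)$ on $Y$. By \eqref{eq:sections} and \eqref{eq:degJ}, its sections have as basis the elements $q^d\sigma^w$ with $d\in Q_+^\vee$ and
\[ [w\alpha_i<0]\le\la\alpha_i,\kappa-d\ra\quad\text{for all }i. \]
This says that $\kappa-d$ is dominant and that $w$ is minimal modulo its stabilizer. These are the elements $q^\kappa\xi_\mu$ with $\mu^+\le\kappa$.

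Extend $\deg_i$ to the monomials $q^\nu$, $\nu\in P^\vee$, by the same formula. Then $\mathbf P$ is defined by the inequalities $\deg_i\le0$, $i\in I$, so it is a ring. For regular dominant $\kappa$ and arbitrary $v,w\in W$ we have $\xi_{v\kappa}\xi_{w\kappa}=q^{-2\kappa}\sigma^v\star\sigma^w$. So all invariants of $X$ occur as structure constants, and by Proposition \ref{P:psi} so do those of $X_J$.
\end{proof}

\subsection{The Toda vector field in the Schubert basis}
For $\nu\in P^\vee$ and $\gamma\in\Fun(W,F)$ define
\begin{equation}\label{eq:nabla}
\nabla(q^\nu\gamma)=q^\nu\Bigl(x_{\nu^\flat}\star\gamma-\frac12\sum_{d\ne0}(d|d)q^dA_d\gamma\Bigr).
\end{equation}

\begin{prop}\label{P:flow}
The operator $\nabla$ is a derivation of the quantum product, and
\begin{equation}\label{eq:toda}
\nabla q^\nu=q^\nu x_{\nu^\flat},\qquad\nabla x_\lambda=\sum_i\epsilon_i\la\lambda,\alpha_i^\vee\ra q_i.
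\end{equation}
For each $\mu$ in the Tits cone there is a finite expansion
\begin{equation}\label{eq:triang}
-\nabla\xi_\mu=\mu^\flat\xi_\mu+\sum_{\mu'\prec\mu}b_{\mu\mu'}\xi_{\mu'}.
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda_\lambda$ be quantum multiplication by $x_\lambda$, and let $\partial_\lambda(q^\nu\gamma)=\la\lambda,\nu\ra q^\nu\gamma$. By \eqref{eq:divisor}, $[\partial_\lambda,\Lambda_{\lambda'}]$ is symmetric in $\lambda$ and $\lambda'$. Let $r$ run over an orthonormal basis of $\h^*$. For $d\ne0$, the coefficient of $q^d$ in $\sum x_r\star x_r$ is $-A_dx_{d^\flat}$. For $d\in\Z c$ this vanishes, since $x_\delta$ is constant. By Proposition \ref{P:chev}, only simple coroots contribute. Therefore
\begin{equation}\label{eq:quadratic}
\sum_r\Lambda_r^2=\sum_rr^2+2\sum_i\epsilon_iq_i.
\end{equation}
We have $\nabla=\sum\Lambda_r\partial_r+\frac12\sum[\partial_r,\Lambda_r]$. Since the $\Lambda$'s commute, the Jacobi identity gives
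\[ [\nabla,\Lambda_\lambda]=\frac12\sum_r\bigl(\Lambda_r[\partial_r,\Lambda_\lambda]+[\partial_r,\Lambda_\lambda]\Lambda_r\bigr)=\frac12\Bigl[\partial_\lambda,\sum_r\Lambda_r^2\Bigr]=\sum_i\epsilon_i\la\lambda,\alpha_i^\vee\ra q_i. \]
Also $[\nabla,q^\nu]=q^\nu\Lambda_{\nu^\flat}$ and $\nabla1=0$. So $\nabla$ is the derivation \eqref{eq:toda} of the $F$-algebra generated by the $x_\lambda$ and the $q^\nu$. Give $\widehat{\QH}_\emptyset$ the topology of pointwise convergence of coefficients, with $F$ discrete. The subring $F\otimes\QH_T^*(X)$ is dense, and $\star$ and $\nabla$ are continuous. Hence $\nabla$ is also a derivation of $\widehat{\QH}_\emptyset$.

Write $\xi_\mu=q^{-\kappa}\sigma^w$. By \eqref{eq:divisor} and \eqref{eq:nabla},
\begin{equation}\label{eq:dachev}
-\nabla\xi_\mu=q^{-\kappa}x_{\kappa^\flat}\sigma^w-\sum_{d\ne0}\Bigl((\kappa|d)-\frac{(d|d)}2\Bigr)q^{d-\kappa}A_d\sigma^w.
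\end{equation}
The sum is finite by Corollary \ref{C:poly} and Proposition \ref{P:chev}. We check that each term has $\deg_i\le0$. For the first term this is clear if $\la\alpha_i,\kappa\ra\ge1$, and otherwise $x_{\kappa^\flat}\sigma^w$ is $s_i$-invariant. For $d\notin\Z\alpha_i^\vee$ it follows from Lemma \ref{L:order}. The only other term is a multiple of $(\la\alpha_i,\kappa\ra-1)q^{\alpha_i^\vee-\kappa}D_i\sigma^w$. It vanishes unless $\la\alpha_i,\kappa\ra\ge2$, and then its $\deg_i$ is at most $0$. So \eqref{eq:dachev} lies in $F\otimes\mathbf P$, and \eqref{eq:clchev} gives the form \eqref{eq:triang}.
\end{proof}

\begin{remark}\label{R:imag}
Taking the coefficient of $q^{kc}$ in \eqref{eq:quadratic} gives the remaining operators:
\[ A_{kc}=-\frac1{2k\delta}\sum_{\substack{\alpha,\beta\in\tilde\Phi\\ \alpha^\vee+\beta^\vee=kc}}(\alpha^\vee|\alpha^\vee)D_{s_\alpha}D_{s_\beta}. \]
Thus \eqref{eq:dachev} gives the coefficients $b_{\mu\mu'}$ explicitly. The Chevalley operators of \cite{MM} are obtained from $\sigma^{s_i}\star$ by dropping these polar terms and setting the equivariant parameters to zero. This explains why they commute only modulo $q^c$, and why their level zero combinations commute.
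\end{remark}

\subsection{Expansion in the group algebra}
\begin{proof}[Proof of Theorem \ref{T:B}(b)]
The characteristic function of $1\in W$ lifts to an idempotent $\mathsf e$ of the complete ring $\widehat{\QH}_\emptyset$. The ideal it generates is free of rank one over $F[[q]]$. So $\gamma\star\mathsf e=\iota(\gamma)\mathsf e$ defines a continuous $F[[q]]$-algebra homomorphism $\iota:\widehat{\QH}_\emptyset\to F[[q]]$. It reduces to evaluation at $1$ modulo $q$, and we extend it linearly over the $q^\nu$.

A derivation kills idempotents. Hence $\iota\nabla=\bar\nabla\iota$, where $\bar\nabla$ is the continuous derivation with $\bar\nabla q^\nu=\iota(x_{\nu^\flat})q^\nu$. Since $\bar\nabla q^d=d^\flat q^d+$ higher terms, $\bar\nabla$ is bijective on the maximal ideal of $F[[q]]$. Define series $\tau_i$ with constant term $1$, and elements $t^\nu$, by
\[ \bar\nabla\log\tau_i=\epsilon_i\,\iota(\sigma^{s_i}),\qquad t^\nu=q^{-\nu}\prod_i\tau_i^{-\la\alpha_i,\nu\ra}. \]
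Since $x_{\nu^\flat}=\nu^\flat-\sum\epsilon_i\la\alpha_i,\nu\ra\sigma^{s_i}$, we get $\bar\nabla t^\nu=-\nu^\flat t^\nu$. Each $t^{-\alpha_i^\vee}$ is $q_i$ times a unit, so these are formal coordinates. We have obtained a homomorphism $\iota:\mathbf P\to F(\!(P^\vee)\!)$.

Write $\iota(\xi_\mu)=\sum m_{\mu\nu}t^\nu$. Applying $\iota$ to \eqref{eq:triang} gives
\begin{equation}\label{eq:rec}
(\nu-\mu)^\flat m_{\mu\nu}=\sum_{\mu'\prec\mu}b_{\mu\mu'}m_{\mu'\nu}.
\end{equation}
Fix $\mu$ and $\nu$. Only finitely many $\mu'\preceq\mu$ have $m_{\mu'\nu}\ne0$. Indeed, this requires $\nu\le\mu'^+\le\mu^+$, and $\iota(\sigma^w)\to0$ as $\ell(w)\to\infty$. If $m_{\mu\nu}\ne0$ and $\nu\ne\mu$, then \eqref{eq:rec} gives a $\mu'\prec\mu$ with $m_{\mu'\nu}\ne0$. This descent must end at $\nu$. So $\nu$ lies in the Tits cone and $\nu\preceq\mu$.

Let $\kappa$ be dominant and $\nu=v\kappa$. For $\mu=w\kappa$, only the $\mu'\in W\kappa$ contribute to \eqref{eq:rec}. The resulting recursion is the one that \eqref{eq:clchev} gives for $\sigma^w(v)$. A solution supported on $w\le v$ is determined by its value at $w=v$. Therefore
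\begin{equation}\label{eq:diag}
m_{w\kappa,v\kappa}=\sigma^w(v)\,M_\kappa(v),\qquad\text{where }M_\kappa(v)=m_{\kappa,v\kappa}.
\end{equation}
The series $\iota(\xi_\kappa)$ is supported in $v(\kappa-Q_+^\vee)$ for every $v\in W$. Hence $M_{\kappa+\kappa'}=M_\kappa M_{\kappa'}$. Also $M_\kappa(1)=1$, and $M_\kappa=1$ for $\kappa\in\C c$.

Let $\omega_i^\vee$ be fundamental coweights, and put $M_i=M_{\omega_i^\vee}$ and $T_i=\iota(\xi_{\omega_i^\vee})=t^{\omega_i^\vee}\tau_i$. By \eqref{eq:toda} we have $\nabla\sigma^{s_i}=-\epsilon_iq_i$, so
\[ T_i\bar\nabla^2T_i-(\bar\nabla T_i)^2=-\epsilon_i^2\,\iota(\xi_{2\omega_i^\vee-\alpha_i^\vee}). \]
Compare the coefficients of $t^{v(2\omega_i^\vee-\alpha_i^\vee)}$. On the left only the exponents $v\omega_i^\vee$ and $vs_i\omega_i^\vee$ contribute, and we get
\begin{equation}\label{eq:exchange}
(v\alpha_i)^2M_i(v)M_i(vs_i)=-\prod_{j\ne i}M_j(v)^{-\la\alpha_j,\alpha_i^\vee\ra}.
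\end{equation}
Since $M_j(vs_i)=M_j(v)$ for $j\ne i$, induction on $\ell(v)$ determines all $M_i(v)$ and shows that they are nonzero. By \eqref{eq:diag}, $m_{\mu\mu}\ne0$. Triangularity now implies that $\iota$ is injective.
\end{proof}

The series $T_i$ are tau functions of the system \eqref{eq:toda}. For Painlev\'e equations, Fourier expansions of this shape were discovered by Gamayun, Iorgov and Lisovyy \cite{GIL}.

\section{The periodic Toda lattice and relations in $\QH^*_\af(J)$}

In this section we set $\delta=0$ and prove Theorem \ref{T:C}. On $\sC/(\delta)$ the operators $D_i$ commute with multiplication by the invariants $p_k$. By \eqref{eq:chev} and Proposition \ref{P:psi}, it follows that $p_k\star\gamma=p_k\gamma$ in every ring $\QC_J/(\delta)$. We define
\[ \QH^*_\af(J)=\QC_J/(\delta,p_1,\dots,p_n). \]
This algebra is free of rank $|W_0|/|W_J|$ over $\C[q_j:j\notin J]$. For untwisted $\g$ and $J=\emptyset$, formula \eqref{eq:chev} becomes the formula defining $\QH^*_\af(G/B)$ in \cite[\S 7]{MM}. If $0\notin J$, then at $q_0=0$ the map $\psi_J$ is the comparison formula of \cite{Wo}, and we recover $\QH^*(G/P_J)$.

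Realize $\fk'$ as the loop algebra of a simple Lie algebra $\mathfrak a$, twisted by a diagram automorphism \cite[Chs.~7--8]{Kac}. The invariant polynomials of $\mathfrak a$ restrict onto the $W_0$-invariants of the fixed part of its Cartan subalgebra. Choose a homogeneous invariant $\hat p_k$ restricting to $p_k$, and let $H_k(\varphi)$ be the constant term of the Laurent series $\hat p_k(\varphi)$. This function is $N$-invariant, so it is regular on $\cY^0$. On the Lax elements \eqref{eq:lax}, the $H_k$ are the integrals of the periodic Toda lattice. They commute for the Poisson bracket $\{x_\lambda,q^d\}=\la\lambda,d\ra q^d$, by the Adler-Kostant-Symes theorem \cite{AvM1}.

\begin{proof}[Proof of Theorem \ref{T:C}(a)]
The first isomorphism is \eqref{eq:integral} at $\delta=0$. By \eqref{eq:sections} and \eqref{eq:null},
\begin{equation}\label{eq:global}
\Gamma(\cY^0,\cO)=\C[q^c,p_1,\dots,p_n].
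\end{equation}
Conjugation by the principal cocharacter preserves constant terms. So $H_k$ is homogeneous of degree $\deg p_k$ on $\cY^0_\emptyset$, and it equals $p_k$ at $q=0$. By \eqref{eq:coxeter} its degree is less than that of $q^c$. Hence \eqref{eq:global} forces $H_k=p_k$ on $\cY^0$. We can lift $p_k$ to $\sC_J$, where $\psi_J$ is the identity. So the restriction of $H_k$ to $\cY^0_J$ is the class $p_k\in\QC_J/(\delta)$, and the second isomorphism follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:C}(b)]
Let $\Theta=\sum\Theta_i$ and $\mathbf R=\bigoplus_{k\ge0}\Gamma(\cY^0,\cO(2k\Theta))$. Let $2\rho_J^\vee$ be the sum of the positive coroots of $\Phi_J$. By Theorem \ref{T:poles}, $q^{2\rho_J^\vee}$ is a section of $\cO(2\Theta)$ with nonvanishing locus
\[ \mathcal V_J=\cY^0_{\le J}\cap\{\varphi_i\ne0\text{ for }i\in J\}\supset\cY^0_J. \]
This set is affine. Indeed, apply Kostant's theorem to the opposite Borel subalgebra. It shows that $\mathcal V_J$ is a vector bundle over the closed subscheme of $\cS_J\times\check L_J^{\mathrm{ad}}$ on which $\delta=0$ and $\Ad(g^{-1})\eta$ lies in the opposite slice. Consequently $\cY^0$ is the open subscheme of $\Proj\mathbf R$ on which some $q^{2\rho_J^\vee}$ is nonzero.

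Consider the polyhedron of real vectors $d=\sum d_i\alpha_i^\vee$ with $d_i\ge0$ and $\la\alpha_i,d\ra\le2$. For each $i$, at most one of these two inequalities is an equality. So its vertices are the points $2\rho_J^\vee$, $J\subsetneq I$, and its recession cone is spanned by $c$. Also $\sC/(\delta)$ is finite over $\C[p_1,\dots,p_n]$. By \eqref{eq:sections}, $\mathbf R$ is therefore contained in a finite module over its subring generated by $q^c$, the $p_k$ and the sections $q^{2\rho_J^\vee}$. So $\mathbf R$ is finite over that subring. It follows that $\cY^0=\Proj\mathbf R$ is projective over $\Spec\C[q^c,H_1,\dots,H_n]$. By \eqref{eq:global} the fibres are connected.

Near $\Theta_i$ we use the coordinates of Lemma \ref{L:functions}(c), writing $r=h^{-1}$ and $z_j=q_jh^{m_j}$. The only nonzero brackets among them are
\begin{gather*}
\{u,r\}=-2(1-ur^2),\qquad\{u,z_j\}=-2m_jurz_j,\\
\{r,z_j\}=m_jr^2z_j,\qquad\{x_\lambda,z_j\}=\la\lambda,\alpha_j^\vee\ra z_j.
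\end{gather*}
Thus the bracket is regular in codimension one, hence on all of $\cY^0$. Where $q^c\ne0$, it has rank $2n$ on the strata of codimension at most one. The function $q^c$ is a Casimir. On a general level set of $q^c$, which is smooth of dimension $2n$, the Pfaffian of the bracket has no zeros in codimension one. So it has none at all. The Hamiltonian fields of the $H_k$ then trivialize the tangent bundle of a general fibre. A connected smooth projective variety with trivial tangent bundle is an abelian variety.
\end{proof}

\section{Examples}

We end with one example for $\delta\ne0$ and one for $\delta=0$.

\begin{example}\label{ex:sl2}
Let $\g$ be of type $A_1^{(1)}$, and let $h=x_{\alpha_1}$. In the following formulas, powers of $h$ are quantum powers. Then $\QH_T^*(X)=R[q_0,q_1,h]$ and
\[ \sigma^{s_0}=\frac{h^2-\alpha_1^2-4q_0-4q_1}{4\delta}. \]
The flow \eqref{eq:toda} reads
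\[ \nabla^2\log q_1=2(q_1-q_0),\qquad\nabla(q_0q_1)=\delta q_0q_1. \]
This is the Painlev\'e III equation of type $D_8$. The divisor $\Theta_1$ parametrizes the movable poles of $q_1$. Coordinates near it are $u=h^2-4q_1$, $r=h^{-1}$ and $z=q_0h^2$, and
\[ \sigma^{s_0}=\frac{u-\alpha_1^2-4zr^2}{4\delta},\qquad q^c=\frac{z(1-ur^2)}4. \]
The manifold $X_{\{1\}}$ is the affine Grassmannian of $\mathrm{SL}_2$. Setting $r=0$, we obtain its quantum cohomology ring $R[u,q]$, with $q=z/4$ and $\sigma^{s_0}=(u-\alpha_1^2)/4\delta$.

By Remark \ref{R:imag}, quantum multiplication by $\sigma^{s_0}$ on $X$ is the operator
\[ \sigma^{s_0}+q_0D_0-\frac{q_0q_1}\delta(D_0D_1+D_1D_0). \]
Applying $\psi_{\{1\}}$, we find on the affine Grassmannian
\[ \sigma^{s_0}\star\sigma^{s_1s_0}=\sigma^{s_0}\sigma^{s_1s_0}-\frac q\delta. \]
So the full ring has no non-equivariant limit in the Schubert basis.
\end{example}

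\begin{example}
Let $\g$ be of type $A_n^{(1)}$ and $J=\{2,\dots,n\}$, so that $K/K_J=\PP^n$. Both $q_0$ and $q_1$ have degree $n+1$. If $\sigma$ is the hyperplane class, its $(n+1)$-st quantum power is a linear combination of $q_0$ and $q_1$. The coefficient of $q_1$ is $1$, as in $\QH^*(\PP^n)$. The reflection of the Dynkin diagram which exchanges $0$ and $1$ preserves $J$ and sends $\sigma$ to $-\sigma$. Hence
\[ \QH^*_\af(J)=\C[\sigma,q_0,q_1]/\bigl(\sigma^{n+1}-q_1-(-1)^{n+1}q_0\bigr). \]
For a fixed value of $q_0q_1$, this is the spectral curve of the periodic Toda lattice with all $H_k=0$. By Theorem \ref{T:C} it is a one dimensional stratum of the completed level set.
\end{example}

\begin{thebibliography}{99}

\bibitem{AC} H.~Abe and P.~Crooks, \emph{Hessenberg varieties, Slodowy slices, and integrable systems}, arXiv:1807.07792.

\bibitem{AHvM} M.~Adler, L.~Haine and P.~van Moerbeke, \emph{Limit matrices for the Toda flow and periodic flags for loop groups}, Math. Ann. 296 (1993).

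\bibitem{AvM1} M.~Adler and P.~van Moerbeke, \emph{Completely integrable systems, Euclidean Lie algebras, and curves}, Adv. Math. 38 (1980).

\bibitem{AvM2} M.~Adler and P.~van Moerbeke, \emph{The Toda lattice, Dynkin diagrams, singularities and Abelian varieties}, Invent. Math. 103 (1991).

\bibitem{Ba} A.~B\u{a}libanu, \emph{The partial compactification of the universal centralizer}, arXiv:1710.06327.

\bibitem{Br1} A.~Braverman, \emph{Instanton counting via affine Lie algebras I}, arXiv:math/0401409.

\bibitem{Br2} A.~Braverman, \emph{Spaces of quasi-maps into the flag varieties and their applications}, arXiv:math/0603454.

\bibitem{BF} A.~Braverman and M.~Finkelberg, \emph{Pursuing the double affine Grassmannian I}, Duke Math. J. 152 (2010).

\bibitem{BFG} A.~Braverman, M.~Finkelberg and D.~Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, arXiv:math/0301176.

\bibitem{BG} J.~Bryan and T.~Graber, \emph{The crepant resolution conjecture}, Proc. Sympos. Pure Math. 80, Part 1 (2009).

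\bibitem{CMP} P.-E.~Chaput, L.~Manivel and N.~Perrin, \emph{Affine symmetries of the equivariant quantum cohomology ring of rational homogeneous spaces}, Math. Res. Lett. 16 (2009).

\bibitem{Ch} C.~H.~Chow, \emph{On D.~Peterson's presentation of quantum cohomology of $G/P$}, arXiv:2210.17382.

\bibitem{DS} V.~Drinfeld and V.~Sokolov, \emph{Lie algebras and equations of Korteweg-de Vries type}, J. Soviet Math. 30 (1985).

\bibitem{FP} W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{GIL} O.~Gamayun, N.~Iorgov and O.~Lisovyy, \emph{How instanton combinatorics solves Painlev\'e VI, V and IIIs}, J. Phys. A 46 (2013).

\bibitem{GK} A.~Givental and B.~Kim, \emph{Quantum cohomology of flag manifolds and Toda lattices}, Comm. Math. Phys. 168 (1995).

\bibitem{GO} M.~Guest and T.~Otofuji, \emph{Quantum cohomology and the periodic Toda lattice}, Comm. Math. Phys. 217 (2001).

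\bibitem{HL} Y.~Huang and C.~Li, \emph{On equivariant quantum Schubert calculus for $G/P$}, arXiv:1506.00872.

\bibitem{Hu} J.~Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge Univ. Press, 1990.

\bibitem{JY} X.~Jin and Z.~Yun, \emph{Mirror symmetry of the affine Toda systems}, arXiv:2605.21159.

\bibitem{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem{Ka} M.~Kashiwara, \emph{The flag manifold of Kac-Moody Lie algebra}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{KS} M.~Kashiwara and M.~Shimozono, \emph{Equivariant K-theory of affine flag manifolds and affine Grothendieck polynomials}, Duke Math. J. 148 (2009).

\bibitem{Kim} B.~Kim, \emph{Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. 149 (1999).

\bibitem{Ko1} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).

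\bibitem{Ko2} B.~Kostant, \emph{Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$}, Selecta Math. 2 (1996).

\bibitem{Ku} S.~Kumar, \emph{Kac-Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

\bibitem{LS} T.~Lam and M.~Shimozono, \emph{Quantum cohomology of $G/P$ and homology of affine Grassmannian}, Acta Math. 204 (2010).

\bibitem{LL} N.~C.~Leung and C.~Li, \emph{Classical aspects of quantum cohomology of generalized flag varieties}, arXiv:1107.4744; see also arXiv:1007.1683.

\bibitem{LRY} C.~Li, K.~Rietsch and M.~Yang, \emph{A Peterson program for general Schubert varieties and mirror symmetry}, arXiv:2609.30242.

\bibitem{Ma} A.-L.~Mare, \emph{Quantum cohomology of the infinite dimensional generalized flag manifolds}, arXiv:math/0105133.

\bibitem{MM} A.-L.~Mare and L.~C.~Mihalcea, \emph{An affine quantum cohomology ring for flag manifolds and the periodic Toda lattice}, arXiv:1409.3587.

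\bibitem{Pe} D.~Peterson, \emph{Quantum cohomology of $G/P$}, lectures at M.I.T., 1997.

\bibitem{Ri} K.~Rietsch, \emph{Totally positive Toeplitz matrices and quantum cohomology of partial flag varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Wo} C.~Woodward, \emph{On D.~Peterson's comparison formula for Gromov-Witten invariants of $G/P$}, Proc. Amer. Math. Soc. 133 (2005).

\end{thebibliography}

\end{document}
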